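# Finite-dimensional generalized harmonic spaces for heterogeneous diffusion and reaction-diffusion equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The local error of the multiscale spectral generalized finite element method is governed by the Kolmogorov $n$-widths of spaces of local solutions. For bounded measurable coefficients these widths decay at least like $\exp(-cn^{1/(d-1)})$, the rate of the Laplacian. It is shown that no converse holds in dimension $d\ge3$: the widths can vanish. On every bounded domain, a scalar coefficient with contrast depending only on $d$ is constructed for which the restrictions of all finite-energy solutions to any compact subset form a finite-dimensional space. A variant of the construction forces every solution to be constant on a prescribed subdomain. In particular, an isotropic medium of bounded contrast can hide an arbitrary inclusion from all boundary measurements, and there is a uniformly elliptic equation on $\mathbb R^d$ whose only entire solutions are the constants. The widths can also vanish for singularly perturbed reaction-diffusion equations, with contrast independent of the perturbation parameter.

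**Key words.** generalized finite element method, multiscale method, Kolmogorov $n$-width, unique continuation, cloaking

**AMS subject classifications.** 65N30, 41A46, 35J15, 35B60, 35R30

## 1. Introduction

Solutions of elliptic equations with rough coefficients are highly compressible away from their sources. This fact underlies hierarchical matrix approximations of Green's functions [4] and the Multiscale Spectral Generalized Finite Element Method (MS-GFEM) of Babuška and Lipton [3]. In the latter, one takes all solutions of the homogeneous equation on an oversampling domain $\omega^*$, restricts them to a subdomain $\omega$, and approximates them from an optimal $n$-dimensional space. The error is a Kolmogorov $n$-width $d_n(\omega,\omega^*)$.

Upper bounds for these widths are now well understood. Decay essentially like $\exp(-cn^{1/(d+1)})$ was proved in [3], and Ma and Melenk [15] obtained parameter-explicit bounds of this form for singularly perturbed reaction-diffusion equations. The exponent was improved to $1/d$ by Ma [14] and to $1/(d-1)$ by Hauck, Ma and Peterseim [12]. Spherical harmonics show that the last exponent cannot be improved for the Laplacian. A related counting problem concerns entire solutions of polynomial growth, which are at most as numerous as harmonic polynomials, up to constants [13].

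These results leave open whether every medium has as many local solutions as a homogeneous one. For $d=2$ [1], and for Lipschitz coefficients [9], unique continuation shows at least that all widths are positive. For $d\ge3$, unique continuation fails by the examples of Pliś [19], Miller [17] and Filonov [8]. Those examples provide particular solutions that vanish on an open set. To make a width vanish, one needs a single coefficient for which the solutions vanishing on $\omega$ form a subspace of finite codimension.

In this paper, we construct such coefficients. They are scalar and bounded away from zero and infinity. For them, the differential equation is exactly equivalent to a discrete Laplace equation on the Whitney cubes of the domain, and every solution is locally determined by finitely many numbers. We can even arrange that only the constants survive on $\omega$. Nothing placed in $\omega$ can then be detected from outside.

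The exact cloaks of Greenleaf, Lassas and Uhlmann [11] are anisotropic and degenerate. Hiding of this kind is impossible for bounded nondegenerate conductivities in the plane [2] and for Lipschitz conductivities in higher dimensions [7]. We recall an announcement [18] of two distinct bounded scalar conductivities in three dimensions with the same boundary measurements. We do not use it, and we claim no priority for nonuniqueness as such. To the best of our knowledge, local solution spaces of finite dimension have not been constructed before.

Our main tool is a theorem that realizes any finite number of Cauchy data exactly by one conductivity, under a positivity condition. Camar-Eddine and Seppecher [6] showed that nonlocal interactions can be approximated by three-dimensional conductivities whose contrast tends to infinity. We use their idea of embedding a network, but we remove the approximation error at a fixed contrast. The error is absorbed into the conductances by means of self-stresses, as in the theory of cable webs [5]. To control it, we use a version of the exponential decay of functions with vanishing local averages, familiar from [16].

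The paper is organized as follows. Section 2 states the results. The realization theorem is proved at the discrete level in Section 3 and at the continuous level in Section 4. Section 5 applies it to construct the coefficients.

## 2. Problem formulation and main results

### 2.1. Generalized harmonic spaces

Throughout, $d\ge3$. A *coefficient* is a measurable symmetric matrix field $A$ with $0<a_{\min}\le A\le a_{\max}<\infty$. A *conductivity* is a scalar coefficient. For a bounded domain $D\subset\mathbb R^d$ and $\varepsilon>0$, let $H_A(D)$ and $H_{A,\varepsilon}(D)$ be the spaces of weak solutions $u\in H^1(D)$ of
$$-\nabla\cdot(A\nabla u)=0\qquad\text{and}\qquad-\varepsilon^2\nabla\cdot(A\nabla u)+u=0,$$
respectively. No boundary condition is imposed.

For $\omega\subset\subset\omega^*$ and a partition of unity function $\chi$ supported in $\overline\omega$, the width studied in [15] is
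$$d_n(\omega,\omega^*)=\inf_{\dim Y\le n}\ \sup_{0\ne u\in H_{A,\varepsilon}(\omega^*)}\ \inf_{v\in Y}\frac{\|\chi u-v\|_{a,\varepsilon,\omega}}{\|u\|_{a,\varepsilon,\omega^*}},$$
where $Y$ ranges over subspaces of $H^1_0(\omega)$ and $\|u\|_{a,\varepsilon,D}^2=\int_D(\varepsilon^2A\nabla u\cdot\nabla u+u^2)$. It vanishes if the space of restrictions $H_{A,\varepsilon}(\omega^*)|_\omega$ has dimension at most $n$.

We denote by $\mathcal W(D)$ the Whitney decomposition of $D$ [20, Chapter VI]. It consists of closed dyadic cubes $Q$ with disjoint interiors and side lengths $\ell_Q\asymp\operatorname{dist}(Q,\partial D)$. The sides of touching cubes differ by a factor of at most $4$. We will use the following standard fact, proved by a cutoff argument:
$$\nabla v\in L^2(D),\quad v/\operatorname{dist}(\cdot,\partial D)\in L^2(D)\quad\Longrightarrow\quad v\in H_0^1(D).\tag{2.1}$$

### 2.2. Main results

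**Theorem 2.1.** *There are constants $\Lambda$ and $C$, depending only on $d$, with the following property. Every bounded domain $D\subset\mathbb R^d$ carries a conductivity $\gamma$ with $\Lambda^{-1}\le\gamma\le\Lambda$ such that, for all open $\omega\subset\subset D$,*
$$\dim H_\gamma(D)|_\omega\le C\,\#\{Q\in\mathcal W(D):Q\cap\omega\ne\emptyset\}.$$

**Theorem 2.2.** *Let $D$ be a bounded Lipschitz domain with connected boundary, and let $\omega\subset\subset D$ be open. There is a conductivity $\gamma$ on $D\setminus\omega$ such that, for every coefficient $A$ on $D$ that equals $\gamma$ outside $\omega$, every $u\in H_A(D)$ is constant on $\omega$.*

For the reaction-diffusion equation we obtain the following.

**Corollary 2.3.** *Let $\omega\subset\subset\omega^*$ be open cubes, let $H$ be the side of $\omega$, and let $\varepsilon>0$.*

*(i) There is a conductivity on $\omega^*$ for which $d_n(\omega,\omega^*)=0$ for all $n\ge1$.*

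*(ii) Let $0<t\le\min\{\varepsilon,H,\tfrac12\operatorname{dist}(\omega,\partial\omega^*)\}$. Any coefficient on $\omega^*$ can be changed in the layer $\{0<\operatorname{dist}(x,\omega)<2t\}$ so that $d_n(\omega,\omega^*)=0$ for $n\ge C(H/t)^{d-1}$. The new values in the layer are scalars in $[C^{-1},C]$, and $C$ depends only on $d$.*

Thus the local approximation of the MS-GFEM on such a patch is exact with finitely many eigenfunctions.

**Corollary 2.4.** *(i) In the setting of Theorem 2.2, the Dirichlet-to-Neumann map of $A$ on $\partial D$ does not depend on $A|_\omega$.*

*(ii) There is a conductivity $\gamma$ on $\mathbb R^d$ such that every solution $u\in H^1_{\rm loc}(\mathbb R^d)$ of $\nabla\cdot(\gamma\nabla u)=0$ is constant.*

No growth condition is imposed in (ii). All of these results are proved in Section 5.

### 2.3. Conductivities with prescribed Cauchy data

Let $G=(-1,1)^d$ and $\Gamma=\partial G$. A function on $\Gamma$ is called *admissible* if it is the restriction of some $\phi\in C^\infty(\overline G)$ such that, for some $\eta>0$ and every $i$, we have $\partial_i\phi=0$ where $|y_i|>1-\eta$. The definition carries over to any cube.

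**Theorem 2.5.** *Let $U,g:\Gamma\to\mathbb R^m$ be admissible, and suppose that $U(\Gamma)$ lies in no affine hyperplane. Suppose also that*
$$g(y)=\int_\Gamma J(y,y')\big(U(y)-U(y')\big)\,dy'\tag{2.2}$$
*for a symmetric measurable function $J$ that is bounded above and below by positive constants. Then there are a conductivity $\gamma$ on $G$ and a function $u\in H^1(G;\mathbb R^m)$ with*
$$u|_\Gamma=U,\qquad\int_G\gamma\nabla u\cdot\nabla\varphi=\int_\Gamma g\varphi\quad\forall\varphi\in H^1(G).$$

The number $m$ is arbitrary. Some components of $U$ and $g$ may vanish together on open subsets of $\Gamma$. The proof occupies the next two sections.

## 3. Realization by an infinite network

### 3.1. Nodes and nodal values

Fix a large integer $j_0$. A *site* of level $j\ge j_0$ is a closed dyadic $(d-1)$-cube $S\subset\Gamma$ of side $\ell_S=\ell_j=2^{-j}$. Its center is denoted by $y_S$. Two sites are adjacent if they intersect and their levels differ by at most one.

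Each site carries $m+1$ *nodes* $x=(S,i)$, $0\le i\le m$, and we write $\ell_x=\ell_S$. Distinct nodes are adjacent if their sites are equal or adjacent. This defines a connected graph of bounded degree, with graph distance $\rho$.

Let $\zeta_0,\dots,\zeta_m$ be the vertices of a simplex in $\mathbb R^m$ with barycenter $0$. We prescribe the nodal values
$$V_{(S,i)}=U(y_S)-\ell_S\,g(y_S)+\ell_S^{5/4}\zeta_i.\tag{3.1}$$
The first two terms form a Taylor polynomial at depth $\ell_S$. The last term makes the values at each site span $\mathbb R^m$ affinely, and it dominates all second-order errors.

A nodal function $f$ is *regular* if $|f_x-f_y|\le C\ell_x$ for adjacent nodes. It is then bounded, and it has Lipschitz boundary values $f^\Gamma$ with $f_{(S,i)}=f^\Gamma(y_S)+O(\ell_S)$. In particular, $V$ is regular and $V^\Gamma=U$.

A *kernel* is a function $k$ on the unordered pairs of distinct nodes. We write
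$$\mathcal E_k(f,f')=\sum_{\{x,y\}}k_{xy}(f_x-f_y)(f'_x-f'_y),$$
where $f$ may be vector-valued. If $T$ is a finitely supported symmetric matrix with zero row sums, then $\sum_{x,y}T_{xy}f_xf'_y=\mathcal E_{-T}(f,f')$. Hence, for finitely supported nodal functions $p,q$ with zero sum, the kernel $(p\odot q)_{xy}=-p_xq_y-p_yq_x$ satisfies
$$\mathcal E_{p\odot q}(f,f')=\langle p,f\rangle\langle q,f'\rangle+\langle q,f\rangle\langle p,f'\rangle.\tag{3.2}$$

The first lemma shows that, as far as $V$ is concerned, every long edge can be replaced by short ones.

**Lemma 3.1.** *If $j_0$ is large, there is $\Theta_0$ with the following property. For all nodes $x\ne y$ there is a kernel $\tau^{xy}$ with $\sum_e|\tau^{xy}_e|\le\Theta_0^{\rho(x,y)}$ and*
$$\mathcal E_{\tau^{xy}}(V,f)=(V_x-V_y)(f_x-f_y)\qquad\forall f.$$
*It is supported on pairs of nodes that are at distance at most $3$ from each other and at most $4\rho(x,y)$ from $x$.*

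*Proof.* We first show that, if $\rho(x,x')=2$, then $V_x$ is an affine combination of the values of $V$ on the ball $B(x',1)$, with uniformly bounded coefficients.

Let $S,S'$ be the sites of $x,x'$, and put $\Phi(y,t)=U(y)-tg(y)$. The mean of $V$ over the nodes of a site $T$ is $\Phi(y_T,\ell_T)$. Let $I$ be the set of indices $i$ with $|(y_{S'})_i|\le1-\eta/2$. Near $S'$, the function $\Phi$ depends only on $(y_I,t)$.

The points $((y_T)_I,\ell_T)$, where $T$ is $S'$ or one of its dyadic children, span $\mathbb R^I\times\mathbb R$ affinely, uniformly at the scale $\ell_{S'}$. Taylor's formula therefore gives
$$V_x=\sum_T\lambda_T\Phi(y_T,\ell_T)+O(\ell_{S'}^{5/4}),\qquad\sum_T\lambda_T=1,\qquad|\lambda_T|\le C.$$
By (3.1), the remainder is a combination of the values $V_{(S',i)}$ with bounded coefficients of zero sum. This proves the claim.

We now use induction on $\rho=\rho(x,y)$. For $\rho\le3$, take the indicator of the pair $\{x,y\}$. For $\rho\ge4$, choose $x'$ and $y'$ on a shortest path from $x$ to $y$, with $\rho(x,x')=\rho(y,y')=2$. The claim provides bounded nodal functions $p,q$ with zero sum and
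$$\langle p,V\rangle=\langle q,V\rangle=0,$$
such that $p-\delta_x$ is supported in $B(x',1)$ and $q-\delta_y$ is supported in $B(y',1)$.

By (3.2), $\mathcal E_{p\odot q}(V,\cdot)=0$. The kernel $p\odot q$ equals $-1$ on $\{x,y\}$. Its other entries are bounded in size and number. They belong to pairs at distance at most $\rho-1$, with endpoints within distance $3$ of $\{x,y\}$. Applying the induction hypothesis to these pairs completes the proof. ∎

### 3.2. Conductances

**Proposition 3.2.** *For large $j_0$ there are a kernel $c^0$ and constants $C$ and $R\ge3$ such that:*

*(a) $0\le c^0_{xy}\le C\ell_x^{d-2}$, and $c^0_{xy}=0$ if $\rho(x,y)>R$;*

*(b) $c^0_{xy}\ge C^{-1}\ell_x^{d-2}$ if $\rho(x,y)\le3$;*

*(c) $\mathcal E_{c^0}(V,f)=\int_\Gamma gf^\Gamma$ for every regular $f$.*

*Proof.* Write $\ell=\ell_{j_0}$. Nodes and sites of levels $j_0,j_0+1,j_0+2$ are called *coarse*, and all others *fine*. The constants in Steps 1–5 do not depend on $j_0$.

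*Step 1: averaging functions.* For a site $S$ of level $j$, define
$$B_j(y)=\Gamma\cap\big(y+[-8\ell_j,8\ell_j]^d\big),\qquad\theta_S(y)=\frac{|S\cap B_j(y)|}{|B_j(y)|}.$$
On each level, the $\theta_S$ form a partition of unity on $\Gamma$. Put $\mu_S=\int_\Gamma\theta_S$ and $\mu_{SS'}=\int_\Gamma\theta_S\theta_{S'}$. Then $\mu_S\asymp\ell_S^{d-1}$, and $\mu_{SS'}\ge c\ell_S^{d-1}$ for sites at graph distance at most $3$.

For admissible $\phi$ and $|k-j|\le3$, we have
$$\sum_{S'\text{ of level }k}\mu_{SS'}\,\phi(y_{S'})=\mu_S\big(\phi(y_S)+O(\ell_j^2)\big).\tag{3.3}$$
To see this, expand $\phi$ to first order and consider each coordinate $y_i$. If $|(y_S)_i|>1-\eta/2$, then $\phi$ is independent of $y_i$ near $S$. Otherwise, $\Gamma$ is locally a product in the variable $y_i$. In that case $\sum_{S'}\theta_{S'}(y)(y_{S'})_i=y_i$, because $B_k(y)$ spans a whole number of grid intervals. Moreover, $\theta_S$ is even about $(y_S)_i$ in the variable $y_i$. Thus all first-order terms cancel.

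*Step 2: an approximate network.* Define
$$\beta=\frac{\sum_{|r|\le3}2^{r/2}}{\sum_{|r|\le3}2^{3r/4}}\in(0,1),\qquad t_s=\kappa\sum_{r=s+1}^3\big(2^{r/2}-2^{-r/2}\big)\quad(s=0,1,2),$$
where $\kappa>0$ is chosen so that $t_0+t_1+t_2=1$. For nodes $x=(S,i)$ and $x'=(S',i')$ of levels $j,k$ with $|j-k|\le3$, set
$$c^1_{xx'}=\frac{\kappa\,\mu_{SS'}}{(m+1)\sqrt{\ell_j\ell_k}}\Big(\beta\delta_{ii'}+\frac{1-\beta}{m+1}\Big).$$
For all other pairs, set $c^1_{xx'}=0$. This kernel satisfies (a) and (b). By (3.1) and (3.3),
$$\sum_{x'\text{ of level }k}c^1_{xx'}(V_x-V_{x'})=\frac{\kappa\mu_S}{(m+1)\sqrt{\ell_j\ell_k}}\Big[(\ell_k-\ell_j)g(y_S)+(\ell_j^{5/4}-\beta\ell_k^{5/4})\zeta_i+O(\ell_j^2)\Big].\tag{3.4}$$

If $x$ is fine, we sum over $k=j-3,\dots,j+3$. The terms with $g$ cancel by symmetry, and those with $\zeta_i$ cancel by the choice of $\beta$. The total is $O(\ell_x^d)$. If $x$ has level $j_0+s$ with $s\le2$, the levels $k<j_0$ are missing, and the total is
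$$-\frac{\mu_S}{m+1}\big[t_s\,g(y_S)+O(\ell^{1/4})\big].\tag{3.5}$$

*Step 3: coupling the coarse nodes.* For coarse nodes of levels $j_0+s$ and $j_0+s'$, let
$$c^2_{xx'}=\frac{t_st_{s'}}{(m+1)^2}\iint\theta_S(y)\theta_{S'}(y')J(y,y')\,dy\,dy'\ \ge\ c\,\ell^{2d-2}.$$
Set $c^2=0$ for all other pairs. By (2.2),
$$\sum_{x'}c^2_{xx'}(V_x-V_{x'})=\frac{\mu_S}{m+1}\big[t_s\,g(y_S)+O(\ell)\big].$$
This cancels the leading term of (3.5). Hence the residual $r_x=\sum_{x'}(c^1+c^2)_{xx'}(V_x-V_{x'})$ is $O(\ell_x^d)$ at fine nodes and $O(\ell^{d-3/4})$ at coarse nodes.

Let $f$ be regular. Summation by parts expresses $\sum r_xf_x$, taken over the levels below $L$, as the sum of two terms. The first is the part of $\mathcal E_{c^1+c^2}(V,f)$ from pairs below level $L$. The second is the sum of $c^1_{xx'}(V_x-V_{x'})f_x$ over $x$ of level less than $L$ and $x'$ of level at least $L$. By (3.4) and $\sum t_s=1$, the second term tends to $-\int_\Gamma gf^\Gamma$ as $L\to\infty$. Therefore
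$$\mathcal E_{c^1+c^2}(V,f)=\int_\Gamma gf^\Gamma+\sum_xr_xf_x.\tag{3.6}$$

*Step 4: removing the fine residuals.* For a site $T$ and $\xi\in\mathbb R^m$, let $\lambda^T(\xi)$ be the barycentric coordinates of $\xi$ with respect to the simplex $\{V_{(T,i)}\}_i$. We regard them as a nodal function supported on the nodes of $T$.

Let $T$ be a fine site with dyadic parent $\widehat T$, and let $x$ be a node whose site is contained in $T$. Put
$$p_{x,T}=\lambda^T(V_x)-\lambda^{\widehat T}(V_x),\qquad q_{x,T}=\lambda^T(r_x)-\lambda^T(0).$$
Both have zero sum, and
$$\langle p_{x,T},V\rangle=0,\qquad\langle q_{x,T},V\rangle=r_x,\qquad|p_{x,T}|\le C\ell_T^{-1/4},\qquad|q_{x,T}|\le C|r_x|\ell_T^{-5/4}.$$
For fixed $T$, the sum of $|r_x|$ over these nodes is $O(\ell_T^d)$. The kernel
$$c^3=\sum_T\sum_xp_{x,T}\odot q_{x,T}$$
is therefore supported on adjacent pairs and satisfies $|c^3_{yy'}|\le C\ell_y^{d-3/2}$. For large $j_0$, this gives $|c^3|\le c^1/2$.

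By (3.2), $\mathcal E_{c^3}(V,f)=\sum_{T,x}r_x\langle p_{x,T},f\rangle$, with absolute convergence. For fixed $x$, the $p_{x,T}$ telescope to $\delta_x-\lambda^{T_x}(V_x)$, where $T_x$ is the ancestor of level $j_0+2$. Consequently,
$$\mathcal E_{c^1+c^2-c^3}(V,f)=\int_\Gamma gf^\Gamma+\sum_{x\text{ coarse}}\widetilde r_xf_x,\qquad|\widetilde r_x|\le C\ell^{d-3/4}.\tag{3.7}$$

*Step 5: removing the coarse residuals.* By (2.2), $\int_\Gamma g=0$ and $\int_\Gamma gU^{\mathsf T}$ is symmetric. Taking for $f$ the constant $1$ and the components of $V$ in (3.7), we find that $\sum\widetilde r_x=0$ and that $M=\sum\widetilde r_xV_x^{\mathsf T}$ is symmetric. Also $|M|\le C\ell^{1/4}$.

Let $N\asymp\ell^{1-d}$ be the number of coarse nodes, and let $\overline V$ and $\Sigma$ be the mean and covariance of their values. Since $U(\Gamma)$ lies in no hyperplane, $\Sigma^{-1}$ stays bounded as $j_0\to\infty$. The vectors $b_x=N^{-1}\Sigma^{-1}(V_x-\overline V)$ satisfy
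$$\sum b_x=0,\qquad\sum V_xb_x^{\mathsf T}=I,\qquad|b_x|\le C\ell^{d-1}.$$
On the coarse nodes, define the symmetric matrix
$$T_{xy}=\widetilde r_x\cdot b_y+b_x\cdot\widetilde r_y-b_x\cdot Mb_y.$$
Its row sums vanish, and $\sum_yT_{xy}V_y=\widetilde r_x$. Moreover, $|T_{xy}|\le C\ell^{2d-2+1/4}\le c^2_{xy}$ for large $j_0$.

We now fix $j_0$. The kernel $c^0=c^1+c^2-c^3+T$ satisfies (c). It also satisfies (a) and (b), since there are finitely many coarse nodes. ∎

## 4. Realization by a conductivity

In this section the network is fixed, and constants may depend on it. We introduce two small parameters $\delta$ and $\sigma$. Constants $C$ are independent of both, while constants $C_\delta$ may depend on $\delta$.

Let $E$ and $E_3$ be the sets of pairs at distance at most $R$ and at most $3$, respectively. Let $\mathcal C$ be the set of kernels $c$ with
$$|c_e-c^0_e|\le c^0_e/2\quad(e\in E_3),\qquad c_e=c^0_e\quad(e\notin E_3).$$

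### 4.1. The medium

Divide each cube of $\mathcal W(G)$ into the same number of congruent cubes, called *voxels*. For $x=(S,i)$, put $z_x=(1-\ell_S)y_S$. The following lemma is the only place where $d\ge3$ is essential. Its proof is given in the appendix.

**Lemma 4.1.** *For a sufficiently fine subdivision, the voxels can be distributed among the nodes so that the following holds. The interior $G_x$ of the union of the voxels of $x$ is nonempty and connected. It lies within a bounded number of Whitney cubes of $z_x$. If $\{x,y\}\in E$, then $G_x$ and $G_y$ share part of a voxel face.*

We call $G_x$ a *grain*. Touching grains belong to nodes at bounded distance. For each $e=\{x,y\}\in E$, choose a cube $C_e$ of side comparable to $\ell_x$, bisected by the common face. We take it well inside the union of the two voxels concerned, and we take these cubes pairwise disjoint.

Next choose a smooth connected open *core* $N_x\subset\subset G_x$ with two properties:

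- It contains all points of each voxel of $G_x$ at distance more than $\delta\ell_x$ from the boundary of that voxel.
- Inside each $C_e$ with $x\in e$, it consists of exactly those points.

The *film* is $F=G\setminus\bigcup_xN_x$. The *resistor* $R_e\subset F$ is the box formed by the part of $\frac12C_e$ between the two cores. Its thickness $h_e$ is comparable to $\delta\ell_x$. Let $s_e$ be the area of its cross-section.

Finally, choose a Lipschitz partition of unity $\{\phi_x\}$ such that $\phi_x=1$ on $N_x$, and $\phi_x$ is supported in $G_x$ and the grains touching it. On $R_e$ with $e=\{x,y\}$, we require that $\phi_x$ be affine and that $\phi_x+\phi_y=1$.

All these choices can be made so that only finitely many local shapes occur, up to translation and dilation. Thus $|\nabla\phi_x|\le C_\delta/\ell_x$, and the scaled Poincaré, trace and extension constants of the cores are bounded by $C_\delta$.

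For $c\in\mathcal C$ and $0<\sigma<1$, define
$$\gamma=\begin{cases}\sigma^{-1}&\text{on the cores},\\ \sigma+c_eh_e/s_e&\text{on }R_e,\\ \sigma&\text{elsewhere}.\end{cases}$$
This is a conductivity, with $\gamma\ge\sigma$ everywhere and $\gamma\le C$ on $F$. Let $a(u,v)=\int_G\gamma\nabla u\cdot\nabla v$, and let $\|\cdot\|_a$ be the associated seminorm.

Let $\mathcal V_0$ be the space of functions in $H^1(G)$ with mean zero on every core. It is a Hilbert space with inner product $a$. Local Poincaré inequalities and (2.1) give $\mathcal V_0\subset H^1_0(G)$.

For regular $f$, the function $If=\sum f_x\phi_x$ is Lipschitz and has trace $f^\Gamma$. Let $\mathcal Hf$ be $If$ minus its $a$-orthogonal projection onto $\mathcal V_0$. Then $\mathcal Hf$ has trace $f^\Gamma$ and core averages $f_x$.

### 4.2. The effective network

**Lemma 4.2.** *For every sufficiently large $\Theta$ there are $\delta,\sigma_0>0$ with the following property. For $\sigma\le\sigma_0$ and $c\in\mathcal C$, there is a kernel $K(c)$ such that*
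$$a(\mathcal Hf,\mathcal Hf')=\mathcal E_c(f,f')+\mathcal E_{K(c)}(f,f')$$
*for all regular $f,f'$, and*
$$|K_{xy}(c)|\le C_\delta\,\sigma\,\ell_x^{d-2}\,\Theta^{-\rho(x,y)}.\tag{4.1}$$
*Each $K_{xy}$ is continuous on $\mathcal C$ for the topology of pointwise convergence.*

*Proof.* Constants in this proof may depend on $\Theta$.

*Step 1: local sources.* Consider the pairs $e=\{x,y\}$ for which the supports of $\phi_x$ and $\phi_y$ overlap. Order each pair once and for all, and put
$$p_e=\delta_x-\delta_y,\qquad\Xi_e=\phi_y\nabla\phi_x-\phi_x\nabla\phi_y,\qquad\ell_e=\ell_x.$$
Since $\sum\phi_x=1$, we have $\nabla If=\sum_e\langle p_e,f\rangle\Xi_e$. The fields $\Xi_e$ are supported in $F$. On $R_e$, we have $\Xi_e=\nabla\phi_x$, and all the other fields vanish. Hence
$$\int_G\gamma\,\Xi_e\cdot\Xi_{e'}=c_e\delta_{ee'}+O(C_\delta\sigma\ell_e^{d-2}),\tag{4.2}$$
and the integral vanishes unless $e$ and $e'$ are at bounded distance.

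Let $L_e(v)=\int_G\gamma\,\Xi_e\cdot\nabla v$. This equals $\sigma\int\Xi_e\cdot\nabla v$ plus $c_e$ times the difference of the means of $v$ over the two ends of $R_e$. For $v\in\mathcal V_0$, the mean over the end on $\partial N_x$ is at most $C_\delta\ell_x^{1-d/2}\|\nabla v\|_{L^2(N_x)}$. Since $\gamma=\sigma^{-1}$ on the cores and $\gamma\ge\sigma$ everywhere,
$$|L_e(v)|\le C_\delta(\sigma\ell_e^{d-2})^{1/2}\|v\|_{a,\Omega_e}\qquad\forall v\in\mathcal V_0.\tag{4.3}$$
Here $\Omega_e$ is the union of $G_x$, $G_y$ and the grains touching them. Define $w_e\in\mathcal V_0$ by $a(w_e,v)=L_e(v)$ for all $v\in\mathcal V_0$.

*Step 2: a weighted estimate.* Fix $e$ and an integer $L$, and write $w=w_e$. Put
$$W_x=(2^d\Theta^2)^{\min\{\rho(x,e),L\}}.$$
Using a Whitney partition of unity, choose a bounded function $W>0$ with $W\asymp W_x$ and $|\nabla W|\le CW/\ell_x$ on $G_x$. These constants are independent of $\delta$, $\sigma$ and $L$.

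Since $w$ has mean zero on $N_x$, its restriction to $N_x$ extends to a function $w^x\in H^1_0(G_x)$ with $\|\nabla w^x\|_{L^2}\le C_\delta\|\nabla w\|_{L^2(N_x)}$. The function $w'=w-\sum w^x$ vanishes on all cores. Set
$$v=\sum_xW_xw^x+Ww'\in\mathcal V_0,\qquad\mathcal N=\sum_xW_x\|w\|^2_{a,N_x}+\int_FW\gamma|\nabla w|^2.$$
Then
$$a(w,v)=\mathcal N+\int_F\gamma\nabla w\cdot\Big(w'\nabla W+\sum_x(W_x-W)\nabla w^x\Big).\tag{4.4}$$
As $\gamma\le C$ on $F$ and $\gamma=\sigma^{-1}$ on the cores,
$$\sum_x\int_FW\gamma|\nabla w^x|^2\le C_\delta\sigma\mathcal N.$$

In a voxel of $G_x$, the function $w'$ vanishes outside a boundary layer of width $\delta\ell_x$. Thus $\|w'\|_{L^2}\le C\delta\ell_x\|\nabla w'\|_{L^2}$ on that voxel. The same inequality holds on each resistor, at whose ends $w'$ vanishes. We apply the first inequality to the part $\sigma$ of $\gamma$ and the second to the remaining part. This gives
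$$\int_F\gamma W^{-1}|\nabla W|^2|w'|^2\le C\delta^2\int_FW\gamma|\nabla w'|^2\le(C\delta^2+C_\delta\sigma)\mathcal N.$$

The integral in (4.4) is therefore at most $(C\delta+C_\delta\sigma^{1/2})\mathcal N$ in modulus. Choosing first $\delta$ and then $\sigma_0$ small, we obtain $a(w,v)\ge\mathcal N/2$.

On the other hand, $a(w,v)=L_e(v)$. Since $W\asymp1$ on $\Omega_e$, we also have $\|v\|_{a,\Omega_e}\le C_\delta\mathcal N^{1/2}$. By (4.3), $\mathcal N\le C_\delta\sigma\ell_e^{d-2}$, uniformly in $L$.

Now apply (4.3) to $a(w_e,w_{e'})=L_{e'}(w_e)$. Take $L$ large and use $\ell_{e'}\le C2^{\rho(e,e')}\ell_e$. We obtain
$$|a(w_e,w_{e'})|\le C_\delta\sigma\ell_e^{d-2}\Theta^{-\rho(e,e')}.\tag{4.5}$$

*Step 3: the kernel.* The projection of $If$ onto $\mathcal V_0$ is $\sum_e\langle p_e,f\rangle w_e$. Hence
$$a(\mathcal Hf,\mathcal Hf')=\mathcal E_c(f,f')+\sum_{e,e'}B_{ee'}\langle p_e,f\rangle\langle p_{e'},f'\rangle,$$
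where
$$B_{ee'}=\int_G\gamma\,\Xi_e\cdot\Xi_{e'}-c_e\delta_{ee'}-a(w_e,w_{e'}).$$
By (4.2) and (4.5), the symmetric matrix $B$ obeys the bound in (4.5). For large $\Theta$ the series converges absolutely, because the graph has bounded degree and $\sum_x\ell_x^d<\infty$. By (3.2), the kernel $K=\frac12\sum_{e,e'}B_{ee'}\,p_e\odot p_{e'}$ gives the required identity and satisfies (4.1).

If kernels in $\mathcal C$ converge pointwise, the corresponding conductivities converge pointwise with uniform bounds. Then each $w_e$ converges in $H^1(G)$, which proves the continuity assertion. ∎

### 4.3. Proof of Theorem 2.5

With the kernels of Lemma 3.1, define
$$\Psi(c)=c^0-\sum_{\{x,y\}}K_{xy}(c)\,\tau^{xy},\qquad c\in\mathcal C.$$
The sum is supported in $E_3$. Fix $e\in E_3$. A pair $\{x,y\}$ at distance $\rho$ contributes to the entry $e$ only if $\rho(x,e)\le4\rho$. There are at most $C^\rho$ such pairs, and each satisfies $\ell_x\le C^\rho\ell_e$. Here $C$ depends only on the graph.

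Choose $\Theta$ large in terms of this constant and $\Theta_0$, and then choose $\delta$ by Lemma 4.2. By (4.1),
$$|\Psi(c)_e-c^0_e|\le C_\delta\sigma\ell_e^{d-2}.$$
By Proposition 3.2(b), $\Psi$ maps $\mathcal C$ into itself once $\sigma$ is small enough.

The set $\mathcal C$ is a countable product of compact intervals, and $\Psi$ is continuous by dominated convergence. The Schauder–Tychonoff theorem yields a fixed point $c$. Let $\gamma$ be the corresponding conductivity, and put $u=\mathcal HV$. Then $u|_\Gamma=U$.

For $\varphi\in C^\infty(\overline G)$, let $f_x$ be the mean of $\varphi$ over $N_x$. Then $f$ is regular, $f^\Gamma=\varphi|_\Gamma$, and $\varphi-\mathcal Hf\in\mathcal V_0$. Lemma 4.2, Lemma 3.1 and Proposition 3.2(c) give
$$a(u,\varphi)=\mathcal E_c(V,f)+\sum_{\{x,y\}}K_{xy}(c)\,\mathcal E_{\tau^{xy}}(V,f)=\mathcal E_{c^0}(V,f)=\int_\Gamma g\varphi.$$
All rearrangements are absolutely convergent by the preceding bounds. The identity extends to $H^1(G)$ by density. ∎

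## 5. Finite-dimensional generalized harmonic spaces

We now place one conductivity from Theorem 2.5 in each Whitney cube of $D$. The Cauchy data are chosen so that every harmonic function on a graph extends to an exact solution.

### 5.1. Local Cauchy data

Two cubes of $\mathcal W(D)$ are *neighbors* if they share a $(d-1)$-dimensional piece of a face. Let $\mathcal K\subset\mathcal W(D)$ be a finite family such that $\mathcal Q=\mathcal W(D)\setminus\mathcal K$ is connected. Let $K$ be the union of the cubes in $\mathcal K$. The case $\mathcal K=\emptyset$ is allowed, and in that case all constants below depend only on $d$. From now on, distances and balls $B_j(Q)$ refer to the graph $\mathcal Q$.

Give neighbors $Q,R\in\mathcal Q$ the conductance $k_{QR}=\min\{\ell_Q,\ell_R\}^{d-2}$. Put $\pi_Q=M_0\ell_Q^{d-2}$, where $M_0=M_0(d)$ is so large that $\sum_Rk_{QR}\le\pi_Q/2$. Let $P$ be the Markov matrix with off-diagonal entries $k_{QR}/\pi_Q$. A function $h$ on $\mathcal Q$ is *harmonic* if $Ph=h$.

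Fix $Q_*\in\mathcal Q$. For $R\in\mathcal W(D)$, put $R^\sharp=Q_*$ if $R$ meets $K$, and $R^\sharp=R$ otherwise. Choose $s\ge2$ such that $R^\sharp\in B_{s-1}(Q)$ whenever $R$ touches $Q\in\mathcal Q$. The numbers
$$c_{RT}=\pi_RP^s(R,T)$$
are symmetric, and they are positive exactly when $T\in B_s(R)$. If $h$ is harmonic at the cubes of $B_{s-1}(Q)$, then $P^sh(Q)=h(Q)$, that is,
$$\sum_Rc_{RQ}\big(h(R)-h(Q)\big)=0.\tag{5.1}$$

**Interpolation.** Let $\psi$ be smooth, with $0\le\psi\le1$, $\psi=1$ on $[-0.55,0.55]$, and support in $[-0.6,0.6]$. For a cube $R$ with center $z_R$, put $\psi_R(x)=\prod_i\psi((x-z_R)_i/\ell_R)$, and define
$$\Pi h=\frac{\sum_R\psi_R\,h(R^\sharp)}{\sum_R\psi_R}.$$
Only cubes touching $Q$ contribute on $Q$. In their rescaled coordinates, the face planes of $Q$ lie in $\frac14\mathbb Z$, where $\psi$ is locally constant. Hence $\Pi h$ is admissible on $\partial Q$. Moreover, $\Pi h=h(Q_*)$ on $K$.

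**Wires.** For each *ordered* pair $(R,T)$ at distance $L\in\{1,\dots,s\}$, choose a shortest path $R=Q_0,\dots,Q_L=T$, called a *wire*. On each common face $Q_{i-1}\cap Q_i$ reserve an open disc, called a *port*, together with a slightly larger concentric disc.

Each face is crossed by boundedly many wires. We can therefore take the larger discs disjoint, away from all edges, and from a fixed finite list of positions scaled to the face. On each port, let $b\ge0$ be a standard smooth bump with compact support and integral $1$.

For a small parameter $\tau>0$, define on the $i$-th port
$$\vartheta=i\tau\quad(i<L),\qquad\vartheta=1-(1-L\tau)\frac b{\max b}\quad(i=L).$$
The port with $i=L$ is called *final*. In both cases $\vartheta$ is constant near the rim, and we extend it by this constant to the larger disc.

**Dirichlet data.** On each port, put
$$U_h=h(R)+\vartheta\,\big(h(T)-h(R)\big).$$
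Outside the larger discs, put $U_h=\Pi h$. In between, take a convex combination of the two expressions with a standard smooth cutoff.

**Flux data.** On the $i$-th port, put
$$g_{h,Q_i}=b\,c_{RT}\big(h(R)-h(T)\big),\qquad g_{h,Q_{i-1}}=-g_{h,Q_i}.\tag{5.2}$$
Elsewhere the fluxes are zero.

On each $\partial Q$, these data are admissible and depend linearly on $h|_{B_s(Q)}$. For $h\equiv1$ they are $U_h=1$ and $g_{h,Q}=0$.

**Lemma 5.1.** *For small $\tau$ there are conductivities $\gamma_Q$ on the cubes $Q\in\mathcal Q$, with uniform upper and lower bounds, such that the following holds. For every harmonic $h$, the function $u_h\in H_{\gamma_Q}(Q)$ with trace $U_h$ has conormal derivative $g_{h,Q}$. Moreover,*
$$\int_Q\big(|\nabla u_h|^2+\ell_Q^{-2}|u_h-h(Q)|^2\big)\le C\ell_Q^{d-2}\sum_{R\in B_s(Q)}|h(R)-h(Q)|^2.\tag{5.3}$$

*Proof.* Consider the space of functions on $B_s(Q)$ that are harmonic at the cubes of $B_{s-1}(Q)$. Choose a basis $1,h_1,\dots,h_m$. If $m=0$, take $\gamma_Q=1$. Otherwise, let $\mathbf h=(h_1,\dots,h_m)$, and let $U,g:\partial Q\to\mathbb R^m$ be the corresponding data. We verify the hypotheses of Theorem 2.5.

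*Step 1: a nonnegative kernel.* Let $Y\subset\partial Q$ be the union of the final ports of the wires ending at $Q$. On such a port,
$$g=\varrho\,(U-\mathbf h(Q)),\qquad\varrho=\frac{c_{RQ}\max b}{1-L\tau}>0.$$
By (5.1), $\int_Y\varrho\,(U-\mathbf h(Q))=0$. Hence the kernel $\varrho(y)\varrho(y')/\int_Y\varrho$ on $Y\times Y$ produces this flux through formula (2.2).

On the first ports of the wires starting at $Q$, we likewise have $g=\varrho\,(U-\mathbf h(Q))$, now with $\varrho=c_{QT}b/\vartheta\ge0$. Again (5.1) applies, and the same formula gives a kernel for these ports.

If a wire from $R$ to $T$ passes through $Q$, let $y$ lie in its entry port and $y'$ in its exit port. Then $\vartheta(y')-\vartheta(y)\ge\tau$. The kernel
$$\frac{c_{RT}\,b(y)b(y')}{\vartheta(y')-\vartheta(y)},$$
extended symmetrically, produces the flux on both ports.

Adding these kernels gives a bounded symmetric $J_0\ge0$ that satisfies (2.2) and has a positive lower bound on $Y\times Y$.

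*Step 2: the remaining values lie inside the convex hull.* The polytope $\mathcal P=\operatorname{conv}\mathbf h(B_s(Q))$ has nonempty interior, by the choice of the basis. Its interior contains $\mathbf h(R)$ for every $R\in B_{s-1}(Q)$. Indeed, a nonnegative function in our space that vanishes at such an $R$ vanishes on all of $B_s(Q)$, by the discrete strong maximum principle.

There is a wire ending at $Q$ from every other cube of $B_s(Q)$. Therefore
$$\operatorname{conv}U(Y)\supset\mathcal P_\tau:=\mathbf h(Q)+(1-s\tau)\big(\mathcal P-\mathbf h(Q)\big).$$
In particular, $U(\partial Q)$ lies in no hyperplane.

Let $Z=\partial Q\setminus Y$. Both ends of a wire passing through $Q$ lie in $B_{s-1}(Q)$, and so do both ends of a wire of length one starting at $Q$. It follows that every value of $U$ on $Z$ is a convex combination of the points
$$\mathbf h(R),\quad R\in B_{s-1}(Q),\qquad\text{and}\qquad\mathbf h(Q)+\tau\big(\mathbf h(T)-\mathbf h(Q)\big),\quad T\in B_s(Q).\tag{5.4}$$
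For small $\tau$, all these points lie in the interior of $\mathcal P_\tau$. Only finitely many local configurations occur up to translation and dilation, so one value of $\tau$ serves for all $Q$.

*Step 3: a strictly positive kernel.* Consider probability densities $\lambda$ on $Y$ that are bounded above and below by positive constants. Their barycenters $\int_Y\lambda U$ form a dense convex subset of $\operatorname{conv}U(Y)$, and so they include its interior. Apply this to the finitely many points (5.4) and take convex combinations. We obtain densities $\lambda_z$, measurable in $z\in Z$ and with uniform bounds, such that $\int_Y\lambda_zU=U(z)$.

Define a symmetric kernel $J_1$ by $J_1=0$ on $Z\times Z$ and
$$J_1(z,y)=\lambda_z(y),\qquad J_1(y,y')=-\int_Z\lambda_z(y)\lambda_z(y')\,dz\qquad(z\in Z,\ y,y'\in Y).$$
Let $J_2=\xi\otimes\xi$, where $\xi=1$ on $Z$ and $\xi=-\int_Z\lambda_z\,dz$ on $Y$.

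Direct substitution shows that $J_1$ and $J_2$ each give zero on the right-hand side of (2.2). For small $\epsilon>0$, the kernel $J_0+\epsilon J_1+\epsilon^2J_2$ has a positive lower bound on all of $\partial Q\times\partial Q$.

*Step 4: uniformity.* Theorem 2.5 now gives a conductivity that realizes $(U,g)$. By linearity, it realizes the data of every harmonic $h$. After $Q$ is rescaled to $G$, only finitely many sets of data occur, and we use one conductivity for each. This gives the uniform bounds. Estimate (5.3) follows from linearity, scaling and the preservation of constants. ∎

### 5.2. Proofs of Theorems 2.1 and 2.2

Let $A=\gamma_Q$ on each $Q\in\mathcal Q$, and let $A$ be any coefficient on $K$. For harmonic $h$, define $u_h$ by Lemma 5.1 on the cubes of $\mathcal Q$ and by $u_h=h(Q_*)$ on $K$. The traces agree across all faces, and the fluxes cancel by (5.2). Thus $u_h\in H^1_{\rm loc}(D)$ is a weak solution of $\nabla\cdot(A\nabla u_h)=0$.

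The next lemma shows that we have found all finite-energy solutions.

**Lemma 5.2.** *Every $u\in H_A(D)$ equals $u_h$ for some harmonic function $h$.*

*Proof.* Let $\mathcal D(f)=\sum_{\{Q,R\}}k_{QR}|f(Q)-f(R)|^2$. The definition of $\Pi$ gives $\|\nabla\Pi f\|^2_{L^2(D)}\le C\mathcal D(f)$.

If $f$ is finitely supported, then $\Pi f\in C_c^\infty(D)$, and Friedrichs' inequality gives $|f(Q)|^2\le C_Q\mathcal D(f)$. Hence the completion $\mathcal D_0$ of the finitely supported functions in the norm $\mathcal D^{1/2}$ is a space of functions on $\mathcal Q$. Moreover, $\Pi\mathcal D_0\subset H^1_0(D)$.

Now let $f(Q)$ be the mean of $u$ over $Q$. Poincaré's inequality gives $\mathcal D(f)<\infty$. Let $f_0$ be the $\mathcal D$-orthogonal projection of $f$ onto $\mathcal D_0$. Then $h=f-f_0$ is harmonic and has finite energy. Write
$$u-u_h=(u-\Pi f)+\Pi f_0+(\Pi h-u_h).$$
The first term satisfies the hypotheses of (2.1) by local Poincaré inequalities, and the third does so by (5.3). Thus $u-u_h\in H^1_0(D)$. Since it solves the homogeneous equation, it vanishes. ∎

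*Proof of Theorem 2.1.* Take $\mathcal K=\emptyset$ and $\gamma=A$. By Lemma 5.2, the restriction of any solution to a Whitney cube $Q$ depends linearly on the values of a function $h$ on $B_s(Q)$. The cardinality of this ball is bounded in terms of $d$. ∎

*Proof of Theorem 2.2.* Let $\mathcal K_0$ be the family of Whitney cubes meeting $\overline\omega$. Since $\partial D$ is Lipschitz and connected, it has a connected open collar in $D$ that avoids these cubes. The cubes meeting the collar form a connected family, which contains all but finitely many Whitney cubes.

Let $\mathcal Q$ be the component of $\mathcal W(D)\setminus\mathcal K_0$ containing this family, and let $\mathcal K$ be its complement. Set $\gamma=\gamma_Q$ on $Q\in\mathcal Q$ and $\gamma=1$ on $K\setminus\omega$. By Lemma 5.2, every solution is constant on $K\supset\omega$. ∎

### 5.3. Proofs of the corollaries

*Proof of Corollary 2.3.* Given a conductivity $\gamma$ on a bounded domain $D$, solve
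$$-\varepsilon^2\nabla\cdot(\gamma\nabla z)=1/z,\qquad z-1\in H^1_0(D).\tag{5.5}$$
To do so, replace the right-hand side by $1/\max\{z,1\}$ and minimize the associated convex functional. The maximum principle gives $z\ge1$, and $z$ is bounded because the source is bounded.

Put $A=z^2\gamma$. We claim that
$$u\in H_{A,\varepsilon}(D)\quad\Longrightarrow\quad zu\in H_\gamma(D).\tag{5.6}$$
Testing (5.5) with $(z-1)u_k^2$, where $u_k$ is a truncation of $u$, shows that $u\nabla z\in L^2(D)$. Hence $zu\in H^1(D)$. For $\varphi\in C_c^\infty(D)$, test the equation for $u$ with $\varphi/z$, and test (5.5) with $u\varphi$. Adding the two identities gives $\int_D\gamma\nabla(zu)\cdot\nabla\varphi=0$, which proves (5.6).

For (i), take $D=\omega^*$ and the conductivity of Theorem 2.2, extended by $1$ to $\omega$. By (5.6), every solution is a multiple of $1/z$ on $\omega$.

For (ii), let $D$ be the layer, and take $\gamma$ from Theorem 2.1. Every point of $D$ lies within $2t$ of the outer boundary, where the complement of $D$ has density at least $1/2$. The weak Harnack inequality at the boundary [10, Theorem 8.26] therefore gives
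$$\sup(z-1)\le(1-c)\sup(z-1)+Ct^2/\varepsilon^2.$$
Thus $1\le z\le C(d)$. We replace the given coefficient by $z^2\gamma$ in $D$.

The middle layer $\{t/2<\operatorname{dist}(x,\omega)<3t/2\}$ meets at most $C(H/t)^{d-1}$ Whitney cubes of $D$. By (5.6) and Theorem 2.1, the restrictions of $H_{A,\varepsilon}(\omega^*)$ to it have dimension at most $C(H/t)^{d-1}$. These restrictions determine the solutions on $\omega$, by uniqueness for the Dirichlet problem. ∎

*Proof of Corollary 2.4.* Every solution has zero gradient in $\omega$. It therefore remains a solution, with the same flux, when $A|_\omega$ is changed. This proves (i).

For (ii), apply Theorem 2.2 with $D=(-2,2)^d$ and $\omega=(-1,1)^d$. Extend the conductivity from $D\setminus\omega$ to $\mathbb R^d$ by $\gamma(2x)=\gamma(x)$. An entire solution is then constant on $2^k\omega$ for every integer $k$. ∎

## 6. Conclusions

In dimension $d\ge3$, uniform ellipticity gives an upper bound on the number of significant local solutions, but no lower bound beyond the constants. For suitable scalar coefficients, the generalized harmonic spaces are locally finite-dimensional and the local approximation of the MS-GFEM terminates. A subdomain can even be shielded completely. For reaction-diffusion equations, a modification in an arbitrarily thin layer makes the local space finite-dimensional, with bounds independent of $\varepsilon$.

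The results concern specially constructed media and one oversampling domain at a time, and the proof gives no useful numerical value for the contrast. It remains open whether finite dimensionality is possible with contrast close to one, or with Hölder continuous coefficients.

## Appendix A. Proof of Lemma 4.1

For each node $x$, choose a Whitney cube $Q_x$ of $G$ containing $z_x$. Each cube is chosen boundedly often, and each cube lies within a bounded number of neighbor steps of some $Q_x$. Two nodes are at bounded graph distance if and only if their cubes are a bounded number of steps apart.

For each $\{x,y\}\in E$, choose a chain of neighboring cubes of bounded length from $Q_x$ to $Q_y$. Each cube lies on boundedly many chains. Give every node a small cube in the interior of $Q_x$, called its body. Give every passage of a chain through a face its own point in the interior of that face. These bodies and points can be taken disjoint and from a fixed finite list of scaled positions.

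Inside each Whitney cube, a bounded number of pairs of bodies and face points must now be joined. Since $d\ge3$, this can be done by disjoint polygonal arcs that, apart from their endpoints, avoid the bodies and the boundary of the cube. Only finitely many patterns occur, and we fix one system of arcs for each. After concatenation, the arcs for different pairs in $E$ are separated by a fixed multiple of the local Whitney size.

For a sufficiently fine subdivision, we may therefore replace the bodies by blocks of voxels and the arcs by disjoint chains of face-adjacent voxels. Assign each block to its node. Cut the chain for $\{x,y\}$ into two connected parts, and assign them to $x$ and $y$. Then the voxels of each node are connected, and the required faces are shared.

Every remaining voxel lies within a bounded number of steps of an assigned one. In order of increasing distance, assign it to the node of a face-adjacent voxel that is one step closer. This preserves connectedness and the bound on the size of the grains. ∎

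## References

[1] G. Alessandrini, *Strong unique continuation for general elliptic equations in 2D*, J. Math. Anal. Appl., 386 (2012).

[2] K. Astala and L. Päivärinta, *Calderón's inverse conductivity problem in the plane*, Ann. of Math., 163 (2006).

[3] I. Babuška and R. Lipton, *Optimal local approximation spaces for generalized finite element methods with application to multiscale problems*, Multiscale Model. Simul., 9 (2011), pp. 373–406.

[4] M. Bebendorf and W. Hackbusch, *Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients*, Numer. Math., 95 (2003), pp. 1–28.

[5] G. Bouchitté, O. Mattei, G. W. Milton, and P. Seppecher, *On the forces that cable webs under tension can support and how to design cable webs to channel stresses*, Proc. R. Soc. A, 475 (2019).

[6] M. Camar-Eddine and P. Seppecher, *Closure of the set of diffusion functionals with respect to the Mosco-convergence*, Math. Models Methods Appl. Sci., 12 (2002).

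[7] P. Caro and K. M. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi, 4 (2016).

[8] N. Filonov, *Second-order elliptic equation of divergence form having a compactly supported solution*, J. Math. Sci., 106 (2001).

[9] N. Garofalo and F.-H. Lin, *Monotonicity properties of variational integrals, $A_p$ weights and unique continuation*, Indiana Univ. Math. J., 35 (1986).

[10] D. Gilbarg and N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[11] A. Greenleaf, M. Lassas, and G. Uhlmann, *On nonuniqueness for Calderón's inverse problem*, Math. Res. Lett., 10 (2003).

[12] M. Hauck, C. Ma, and D. Peterseim, *Local approximation of $A$-harmonic functions and the super-localization conjecture*, arXiv:2610.25230, 2026.

[13] P. Li and J. Wang, *Counting dimensions of $L$-harmonic functions*, Ann. of Math., 152 (2000).

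[14] C. Ma, *A unified framework for multiscale spectral generalized FEMs and low-rank approximations to multiscale PDEs*, arXiv:2311.08761, 2023.

[15] C. Ma and J. M. Melenk, *Exponential convergence of a generalized FEM for heterogeneous reaction-diffusion equations*, arXiv:2209.01957, 2022.

[16] A. Målqvist and D. Peterseim, *Localization of elliptic multiscale problems*, Math. Comp., 83 (2014).

[17] K. Miller, *Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with Hölder continuous coefficients*, Arch. Rational Mech. Anal., 54 (1974).

[18] OpenAI, preprint on nonuniqueness for bounded measurable scalar conductivities in three dimensions, 2026 (cited from memory; not verified).

[19] A. Pliś, *On non-uniqueness in Cauchy problem for an elliptic second order differential equation*, Bull. Acad. Polon. Sci., 11 (1963).

[20] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.
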